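\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\La}{\Lambda}

\title[Endoscopic congruences and the main conjecture]{Endoscopic congruences and the anticyclotomic main conjecture for $\GL(n_1)\times\GL(n_2)$}
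\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi_1,\Pi_2$ be ordinary conjugate self-dual cuspidal representations of arbitrary ranks over an imaginary quadratic field. We construct an anticyclotomic $p$-adic $L$-function for $L(1,\Pi_1\times\Pi_2^\vee)$ and show that it generates the congruence ideal of the associated endoscopic family on a definite unitary group. We then prove both divisibilities of the Iwasawa main conjecture for it, up to powers of $p$. The results hold under local hypotheses, a sign condition and, for the main conjecture, a large image hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A prime dividing a special $L$-value is expected to appear in two other places: as the modulus of a congruence between automorphic forms, and in the order of a Selmer group. Hida \cite{Hi81} found the first phenomenon for the adjoint $L$-function of an elliptic cusp form, by expressing its value at $1$ as the discriminant of a lattice. Lemma and Ochiai \cite{LO} did the same for an endoscopic representation of $\mathrm{GSp}(4)$ lifted from two elliptic cusp forms $f_1,f_2$. They deduced that suitable primes dividing its adjoint $L$-value give congruences with stable representations. The factor responsible for these congruences is the Rankin--Selberg value $L(1,f_1\times f_2)$.

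One would like to know that such a value measures the endoscopic congruences exactly, and that these in turn measure a Selmer group. For a pair of Hecke characters varying in a $p$-adic family, this is the approach of Hida and Tilouine to the anticyclotomic main conjecture \cite{HT93,HT94,Hi06}. In this article we prove both statements for a pair of cuspidal representations of arbitrary ranks.\\

Let $F$ be an imaginary quadratic field. Let $\Pi_1,\Pi_2$ be conjugate self-dual cuspidal representations of $\GL_{n_1}(\A_F)$ and $\GL_{n_2}(\A_F)$, and put $n=n_1+n_2$. Let $p>n$ be a prime which splits as $\p\bar\p$ in $F$. We identify $\overline\Q_p$ with $\C$, and take coefficients in a large finite extension $E$ of $\Q_p$ with ring of integers $\OO$. We assume:
\begin{enumerate}
\item[(i)] $\Pi_1\boxplus\Pi_2$ is the base change of an automorphic representation of the unitary group $G$ of a positive definite hermitian space over $F$;
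\item[(ii)] $\Pi_1$ and $\Pi_2$ are unramified at the split primes other than $p$.
\end{enumerate}
Let $\rho_l$ be the Galois representation attached to $\Pi_l|\det|^{(1-n)/2}$, for $l=1,2$. By (i), $\rho_1\oplus\rho_2$ has distinct Hodge--Tate weights $k_1>\dots>k_n$, where the cyclotomic character $\varepsilon$ has weight $1$. We also assume:
\begin{enumerate}
\item[(iii)] each $\rho_l|_{G_\p}$ is upper triangular with decreasing weights; if $\delta_i$ is the diagonal character of weight $k_i$, then $\bar\delta_i/\bar\delta_j\notin\{1,\bar\varepsilon\}$ for all $i\ne j$.
\end{enumerate}

Let $F_\infty/F$ be the anticyclotomic $\Z_p$-extension and $\Gamma$ its Galois group. Put $\La=\OO[[\Gamma]]$ and $\breve\La=\breve\OO[[\Gamma]]$, where $\breve\OO$ is the completion of the maximal unramified extension of $\OO$. Let $\Sigma_l$ be the set of $i$ such that $\delta_i$ occurs in $\rho_l$. For a finite order character $c$ of $\Gamma$, the component of $\Pi_1c\boxplus\Pi_2$ at $\p$ is induced from characters $\nu_{1,c},\dots,\nu_{n,c}$, numbered like the $\delta_i$ (see \S\ref{chars}). The modified Euler factor predicted by Coates and Perrin-Riou is
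\[
\mathcal E_p(c)=\prod\gamma(0,\nu_{j,c}/\nu_{i,c},\psi_p),
\]
where the product is over the pairs $i<j$ with one index in $\Sigma_1$ and the other in $\Sigma_2$.

The representations $\Pi_1c\boxplus\Pi_2$ form a $\La$-adic family on $G$. In Definition \ref{eta} we define its discriminant $\eta\in\La$, the self-pairing of a primitive $\La$-adic eigenform. After inverting $p$, the congruence module of the family is $\La/\eta$.

\begin{thm}[Theorem \ref{main1}]\label{A}
Assume {\rm(i)--(iii)}. There exist $\mathcal L\in\breve\La$ and $\Omega\in\C^\times$ such that $\mathcal L\breve\La=\eta\breve\La$ and
\[
\mathcal L(c)=\mathcal E_p(c)\,\frac{L^{(p)}(1,\Pi_1c\times\Pi_2^\vee)}{\Omega}
\]
for every finite order character $c$ of $\Gamma$.
\end{thm}

Here $L^{(p)}$ omits the Euler factors above $p$. Theorem \ref{A} is proved in Section \ref{sL}.

Put $V=\Hom(\rho_2,\rho_1)$ and choose a stable lattice $T$. For $v\mid p$ let $T_v^-$ be the quotient of $T|_{G_v}$ carrying the negative weights. Let $S$ consist of $p$ and a large finite set of non-split primes. For a $\La$-module $D$, on which $G_F$ acts through the tautological character $[\,\cdot\,]:G_F\to\La^\times$, put
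\begin{equation}\label{sel}
\Sel(D)=\ker\Big(H^1(G_{F,S},T\otimes D)\to\bigoplus_{v\mid p}H^1(F_v,T_v^-\otimes D)\Big).
\end{equation}
Let $\mathcal X=\Sel(\La^\vee)^\vee$, where $\vee$ is the Pontryagin dual. Non-split primes split completely in $F_\infty$, and $V$ is pure of weight $0$. So imposing the unramified condition away from $p$ changes $\mathcal X$ only by $p$-power torsion. Our last hypotheses are:
\begin{enumerate}
\item[(iv)] $\bar\rho_1$, $\bar\rho_2$ and $V|_{G_{F(\mu_{p^\infty})}}$ are absolutely irreducible;
\item[(v)] there is $\tau\in G_{F_\infty(\mu_{p^\infty})}$ such that $\bar\rho_1(\tau)$ and $\bar\rho_2(\tau)$ have simple eigenvalues, exactly one of which is common to both, and such that the function $\det(1-g\,|\,V)$ on $G_{F_\infty(\mu_{p^\infty})}$ vanishes at $\tau$ but on no neighbourhood of $\tau$.
\end{enumerate}

\begin{thm}[Theorem \ref{main2}]\label{B}
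Assume {\rm(i)--(v)}. Then $\mathcal X$ is a torsion $\La$-module and
\[
\mathrm{char}_\La(\mathcal X)=(\eta)=(\mathcal L)\qquad\text{in }\breve\La[1/p].
\]
\end{thm}

This is Greenberg's main conjecture \cite{Gr94} for the anticyclotomic deformation of $V$, up to powers of $p$. We prove it at the end of Section \ref{sMC}. We say nothing about $\mu$-invariants. The weights of $\rho_1$ and $\rho_2$ may interlace in any way compatible with (i), and $V$ need not have regular weights. Remark \ref{ex} gives examples for all $n_1,n_2\ge2$, namely twists of $\mathrm{Sym}^{n_1-1}\otimes\mathrm{Sym}^{n_2-1}$ of two elliptic curves.\\

Congruences with Yoshida lifts were used to construct Selmer classes in \cite{BDSP12,AK13}. Hsieh and Palvannan \cite{HP25} show, under suitable hypotheses, that the congruence ideal of a family of Yoshida lifts divides a characteristic ideal; Corollary \ref{easy} is the analogue of their result. For $n_1=n_2=1$, a case which (v) excludes, Lee \cite{Le25} constructs an Euler system from congruences on $\mathrm U(2)$ at auxiliary levels, following an idea of Urban. In higher rank, anticyclotomic $p$-adic $L$-functions for the central values of $\GL(n)\times\GL(n+1)$ are constructed in \cite{Ha21,Li23}, and one divisibility of their main conjecture is proved in \cite{LTX24}. We know of no earlier construction of $\mathcal L$ for general $(n_1,n_2)$, nor of either divisibility in Theorem \ref{B}.\\

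In low rank one computes $\eta$ from an explicit theta lift or from a Petersson norm formula. We use instead the periods of the endoscopic family against an ordinary form $\Phi$ on $\mathrm U(n+1)$, interpolated as in \cite{Li23}. For the representation $\Pi_1a\boxplus\Pi_2b$, the Ichino--Ikeda formula gives
\[
(\text{period})^2=\frac{\eta(a/b)}{\mathcal E_p(a/b)L^{(p)}(1,\Pi_1a/b\times\Pi_2^\vee)}\,A_\Phi(a)\,B_\Phi(b).
\]
Grobner and Lin \cite{GL21} used factorizations of this kind to prove algebraicity results. Here the left side is a power series in $a$ and $b$, so the three factors on the right can be separated by their divisors. We show that the first is a unit, up to a constant, by proving that the periods have no common zero (Theorem \ref{nonvan}). This is an ordinary, mod $p$ version of the Burger--Sarnak principle \cite{BS91}. It is proved with Poincar\'e series, as in \cite{PS08}, attached here to apartments of the building at $p$.

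The divisibility $\eta\mid\mathrm{char}(\mathcal X)$ is the Fitting ideal inequality of \cite{Wi95}. For the converse we use neither an Euler system nor an $R=\mathbb T$ theorem. We prove the same divisibility after twisting by a character ramified at primes chosen as in \cite{MR04}, and take an ultraproduct as in \cite{Sc18}. This adds a variable $t$. We then show that the zeros of the characteristic series move much faster with $t$ than those of its quotient by $\eta$ can move. Hence that quotient has no zeros.

\section{Notation and conventions}

\subsection{Characters}\label{chars}
Uniformizers correspond to geometric Frobenius elements, and $\psi_v$ is the standard additive character of $\Q_v$. We enlarge $E$ finitely many times without comment, and $\varpi$ is its uniformizer. A \emph{point} of $\La$ is a continuous character $\Gamma\to\overline\Q_p^\times$. Anticyclotomic characters are viewed as characters of $\mathrm U(1)$ through $x\mapsto x/\bar x$. All those considered below, except the character $\beta$ of Section \ref{sNV}, have pro-$p$ image and are trivial at the non-split places.

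On $F_\p^\times=\Q_p^\times$ put
\[
\nu_i(x)=\delta_i(x)x^{-k_i}|x|^{(n-1)/2},\qquad\chi_i=\delta_i\varepsilon^{i-1},\qquad\mu_i=k_i+i-1.
\]
Let $\nu_{i,c}$ be $\nu_ic_\p$ for $i\in\Sigma_1$ and $\nu_i$ for $i\in\Sigma_2$. By (iii), no ratio of two of these is $1$ or $|\cdot|^{\pm1}$. Thus $(\Pi_1c\boxplus\Pi_2)_\p$ is an irreducible principal series. It is tempered, so the $\nu_{i,c}$ are unitary. In particular
\[
C(c)=\mathcal E_p(c)L^{(p)}(1,\Pi_1c\times\Pi_2^\vee)
\]
is finite and non-zero.

\subsection{Unitary groups}
Choose an orthogonal basis of the hermitian space, with Gram matrix $\mathbf d$. Adding an orthogonal vector $\mathbf e$ of norm $1$ gives a unitary group $G'\supset G$. Objects attached to $G'$ carry a prime. At a split prime, a choice of place of $F$ identifies $G\subset G'$ with $\GL_n\subset\GL_{n+1}$; at $p$ we choose $\p$. We write $B,\bar B$ for the upper and lower Borel subgroups, and $N$ for the unipotent radical of $B$.

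Let $\theta(x)=\bar x\mathbf d^{-1}$, where $\mathbf d$ is placed at the split primes. This is an involution of $G(\Q)\backslash G(\A)$ and of $G'(\Q)\backslash G'(\A)$. For $g$ at a split prime, $\theta(xg)=\theta(x)\,{}^tg^{-1}$.

We use the following consequences of the endoscopic classification, as stated in \cite{Mo15,KMSW14} (see also \cite{Sh14}), and of \cite{Ca12,Ca14}.
\begin{enumerate}
\item[(U1)] An automorphic representation $\pi$ of $G$ or $G'$ has a base change, an isobaric sum of discrete representations which agrees with $\pi$ at all split primes. We call $\pi$ \emph{generic} if the summands are cuspidal.
\item[(U2)] A generic $\pi$ is everywhere tempered and has multiplicity one. It has a Galois representation compatible with the local Langlands correspondence. By \cite{MVW87}, $\varphi\mapsto\varphi\circ\theta$ then maps $\pi$ onto $\bar\pi$.
\item[(U3)] The multiplicity formula involves only the non-split places. So the representations of $G$ with base change $\Pi_1c\boxplus\Pi_2$ are indexed by their components $\pi_{\rm ns}$ at the non-split primes, which run through a set independent of $c$.
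\end{enumerate}
Fix a neat level $K^p\subset G(\A_f^p)$ under which some $\pi_{\rm ns}$ has fixed vectors. We take it equal to $\GL_n(\Z_v)$ at split primes, stable under conjugation at the other primes, and hyperspecial outside $S$.

\subsection{Auxiliary levels}\label{aux}
Let $Q$ be a finite set of large split primes $q\equiv1\pmod{p^d}$, each with a chosen place $\q$, which we use to identify $G(\Q_q)$ with $\GL_n(\Q_q)$. A fixed generator of $\Z_p(1)$ determines a generator $\sigma_v$ of the $p$-part of tame inertia at each $v\mid q$. Let $h_F$ be the class number of $F$, and put
\[
R_Q=\La[t]/((1+t)^{p^d}-1),\qquad\vartheta=(1+t)^{h_F}-1.
\]
By class field theory there is a character of the ring class group of conductor $\prod q$, with values in $(1+t)^\Z$, which sends every $\sigma_\q$ to $1+\vartheta$. Let $\Psi_Q:G_F\to R_Q^\times$ be its product with $[\,\cdot\,]$. For $Q=\emptyset$ we put $R_Q=\La$, $\Psi_Q=[\,\cdot\,]$ and $\vartheta=1$. A homomorphism $R_Q\to\overline\Q_p$ is \emph{classical} if it has finite order on $\Gamma$. An element of $R_Q$ which vanishes at all classical points is zero.

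Let $\PP_q\subset\GL_n(\Z_q)$ be the standard parahoric subgroup of type $(n_1,n_2)$. Let $K_Q\subset K^p$ be the level with components $\PP_q$ for $q\in Q$. Let $\omega_Q$ be its character given at each $q$ by $\Psi_{Q,\q}$ of the determinant of the upper left block. Finally put $y_q=\mathrm{diag}(q1_{n_1},1_{n_2})$ and $\theta_Q(x)=\theta(x)\prod_qy_q$.

\section{Integral ordinary forms}

\subsection{Hida theory}
Let $Y=G(\Q)\backslash G(\A_f)$ and $z=\mathrm{diag}(p^{n-1},\dots,p,1)$. Put $N_r=z^rN(\Z_p)z^{-r}$. For $r\ge1$ the set $I_r=N_r\bar B(\Z_p)$ is a group.

Let $R$ be a complete noetherian local $\OO$-algebra with finite residue field. Let $\kappa$ be an $R$-valued character of $B(\Z_p)/N(\Z_p)$. Consider continuous functions $m:Y\to R$ which transform by $\kappa$ under $B(\Z_p)$ and by a given character under a neat tame level. For dominant diagonal $y$ put $U_ym=\sum_{u\in N_0/yN_0y^{-1}}uy\,m$. The \emph{ordinary forms} of weight $\kappa$ are the image of $\lim_jU_z^{j!}$.

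They form a finite free $R$-module whose formation commutes with base change. If $\kappa$ is a dominant algebraic weight $\mu$ times a finite order character, then they lie in the locally algebraic functions $\bigoplus_\pi\pi_f\otimes W_\mu$. Here $W_\mu$ is the algebraic representation of highest weight $\mu$, and $\pi$ runs over the automorphic representations of the corresponding weight \cite[\S2]{Ge19}.

For a principal series induced from $\bar B$, let $f_r$ be the vector supported on $\bar BN_r$ and equal to $1$ on $N_r$. An ordinary eigenform in a representation $\pi$ whose component at $p$ is an irreducible regular principal series has the shape
\begin{equation}\label{shape}
m=\varphi\otimes w_\mu,\qquad\varphi_p=f_0,
\end{equation}
where $w_\mu$ is a highest weight vector.

\subsection{The pairing}
For an ordinary form $m$ put $m_r=z^rU_z^{-r}m$. Modulo any fixed open ideal of $R$, and for large $r$, the function $m_r$ transforms under $I_r$ by the character extending $\kappa$, and
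\begin{equation}\label{dist}
\sum_{u\in N_r/N_{r+1}}u\,m_{r+1}=m_r.
\end{equation}
For ordinary forms of weight $\kappa$, level $K_Q$ and character $\omega_Q$ we may therefore define
\[
(m,m')=\lim_r\sum_{x\in Y/K_QI_r}m_r(x)\,m'(\theta_Qx).
\]

\begin{lem}\label{perfect}
This pairing is symmetric and perfect. The $U_y$, and the double coset operators of diagonal matrices at the other split primes, are self-adjoint.
\end{lem}

\begin{proof}
We work modulo an open ideal. For large $r$, the ordinary forms are the ordinary part of the module of functions which are equivariant under $K_Q\,{}^tI_r$, and ${}^tI_r=z^{-r}I_rz^r$. The involution $x\mapsto\theta_Q(x)z^r$ normalizes this level and inverts its character. So $\beta_r(m,m')=\sum_xm(x)m'(\theta_Q(x)z^r)$ is symmetric and perfect on that module. The involution inverts diagonal matrices, so the operators in question are self-adjoint. Hence $\beta_r$ is perfect on the ordinary part. Finally $(m,m')=\beta_r(U_z^{-r}m,m')$.
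\end{proof}

\subsection{The endoscopic line}\label{line}
Let $\chi_Q$ be the character of the diagonal torus obtained from $\chi=(\chi_i)$ by multiplying $\chi_i$ by $\Psi_{Q,\p}$ for $i\in\Sigma_1$. Let $\lambda_Q$ be the $R_Q$-valued system of Hecke eigenvalues of $\rho_1\Psi_Q\oplus\rho_2$ at the split primes outside $Q\cup\{p\}$, extended by $U_y\mapsto\chi_Q(y)$. Let $M_Q$ be the module of ordinary forms over $R_Q$ of weight $\chi_Q$, level $K_Q$ and character $\omega_Q$, localized at the maximal ideal of $\lambda_Q$. We write $M=M_\emptyset$.

Consider a classical point with $\vartheta\ne0$. At each split prime, the component of $\Pi_1\Psi_Q\boxplus\Pi_2$ contains exactly one line of the prescribed type. So the $\lambda_Q$-eigenspace is $\bigoplus\pi_{\rm ns}^{K^p}$, which by (U3) does not depend on the point. The summands are orthogonal. On each of them the pairing is a non-zero multiple of the local pairing between $\pi_{\rm ns}$ and $\pi_{\rm ns}\circ\theta$.

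Fix one summand and a non-isotropic vector $v_{\rm ns}$ in it. The line which it spans in the eigenspace is the \emph{endoscopic line}. By the density theorem there is an element $e$ of the Hecke algebra at $S\setminus\{p\}$, with coefficients in $E$, which acts on $\bigoplus\pi_{\rm ns}^{K^p}$ as the orthogonal projector onto $v_{\rm ns}$.

The $\lambda_\emptyset$-eigenvectors of $M$ fixed by $e$ form the kernel of a map of free $\La$-modules. This map has a one-dimensional kernel at every classical point. So its kernel is saturated and reflexive of rank one, hence free.

\begin{defn}\label{eta}
Let $\phi$ be a generator of this kernel. The discriminant of the endoscopic family is $\eta=(\phi,\phi)\in\La$.
\end{defn}

The coordinates of $\phi$ have no common factor. Hence $\phi(c)\neq0$ at every point $c$, and $\eta(c)\ne0$ when $c$ has finite order.

\section{Periods and Petersson norms after Ichino and Ikeda}

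\subsection{Definition of the periods}
By \cite[\S1.3]{LLSS}, the map $g\mapsto(g\bar B,g\xi\bar B')$ is an open immersion of $\GL_n$ into the product of the two flag varieties, where $\xi=z_nz_{n+1}^{-1}$ in the notation used there. Let $K_r\subset\GL_n(\Q_p)$ be the inverse image of $N_r\bar B\times\xi N'_r\bar B'$. These sets shrink to $\{1\}$. So for large $r$ we have $K_r=I_r\cap\xi I'_r\xi^{-1}$, and the map $K_r/K_{r+1}\to I_r/I_{r+1}\times I'_r/I'_{r+1}$ is bijective.

Let $m$ and $\Phi$ be ordinary forms on $G$ and $G'$, both fixed by a neat open subgroup $K_1^p\subset G(\A_f^p)$. Put
\[
P(\Phi,m)=\lim_r\sum_{x\in Y/K_1^pK_r}\Phi_r(x\xi)\,m_r(x).
\]
By \eqref{dist} the sums stabilize modulo every open ideal. Shrinking $K_1^p$ multiplies $P$ by the index.

Fix a dominant weight $\mu'$ such that $W_{\mu'}\otimes W_\mu$ contains a non-zero $\GL_n$-invariant vector.

\begin{lem}\label{compare}
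Let $m$ and $\Phi$ have the shape \eqref{shape}, with weights $\mu$ and $\mu'$. Let $\varphi_r,\varphi'_r$ be obtained by replacing $f_0,f_0'$ by $f_r,f_r'$. Up to non-zero constants depending only on the weights, the tame levels and the measures, we have for large $r$
\[
P(\Phi,m)=\frac1{\vol(K_r)}\int\xi\varphi'_r\otimes\varphi_r,\qquad
(m,m)=\frac1{\vol(I_r)}\int\varphi_r\otimes(\varphi\circ\theta).
\]
The integrals are over $G(\Q)\backslash G(\A)$, with the invariant vector at infinity. In the second formula $Q=\emptyset$.
\end{lem}

\begin{proof}
We have $m_r=\varphi_r\otimes w_\mu$. If $w$ has weight $\mu_0\ne\mu$, then $\varphi_r\otimes w$ is a unit times $(\mu/\mu_0)(z)^rz^r(\varphi\otimes w)$, so it tends uniformly to $0$. The same holds for $\Phi$. Translate the invariant vector by $(\xi^{-1},1)$ and expand it in weight vectors. Its highest weight coefficient is non-zero, because the orbit is open. So the limit defining $P$ is unchanged, up to a constant, if $\xi w_{\mu'}\otimes w_\mu$ is replaced by the invariant vector. The summand is then the classical integrand, and the sum is independent of large $r$ by \eqref{dist}. The second formula is proved in the same way.
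\end{proof}

A \emph{test form} is an $\OO$-valued ordinary form $\Phi$ on $G'$ of the shape \eqref{shape} and weight $\mu'$, in a generic representation $\pi'$, whose component at every split prime other than $p$ is the essential vector of \cite{JPSS81}. For $m\in M$ put
\[
P_\Phi(m)=P(\Phi,m\cdot[\det])\in\La[[\Gamma]].
\]
We write $c$ for the variable of $\La$, and $b$ for the new variable.

To extend this to $M_Q$ we use Howe vectors. For $q\in Q$ let $J'$ be the pro-$q$ group of $g\in\GL_{n+1}(\Q_q)$ such that the $(i,j)$ entry of $g-1$ lies in $q^{1-2(j-i)}\Z_q$. Put $J=J'\cap\GL_n$. Let $e_q$ be the idempotent of the character $\psi_q(\sum g_{i,i+1})$ of $J'$.

Let $W'$ be a spherical Whittaker function with $W'(1)=1$. Then $e_qW'(1)=1$. Comparing its left and right equivariance, one column at a time, shows that the restriction of $e_qW'$ to $\GL_n$ is supported on $NJ$. Writing $Z$ for the Rankin--Selberg integral at $1/2$, we get
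\begin{equation}\label{howe}
Z(e_qW',W)=\vol(N\backslash NJ)\,W(1)\quad\text{if $W$ is fixed by $J\cap\bar B$.}
\end{equation}

For $m\in M_Q$ form $P(\prod_qe_q\Phi,m\cdot[\det])$, using the level $J\cap\PP_q$ at $q$. The Galois conjugates of $e_q$ are its conjugates by the matrices $\mathrm{diag}(a^n,\dots,a,1)$ with $a\in\Z_q^\times$. These fix $\Phi$ and act on $m$ by $\omega_Q$. So after multiplication by the corresponding Gauss sums, which are units, the period lies in $R_Q[[\Gamma]]$. We call the result $P_\Phi(m)$.

\subsection{Factorization}

\begin{pro}\label{II}
Fix $Q$, and a value of $t$ with $\vartheta\ne0$. For every test form $\Phi$ there are functions $A_\Phi,B_\Phi$ on the finite order characters of $\Gamma$ with the following property. If $b,c$ have finite order and $m$ lies in the endoscopic line at $(c,t)$, then
\[
P_\Phi(m)(b)^2=h(m)\,A_\Phi(cb)\,B_\Phi(b),
\]
where $h(m)$ is independent of $\Phi$ and $b$. If $Q=\emptyset$, we may take $h(m)=(m,m)/C(c)$.
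\end{pro}

\begin{proof}
We absorb the tame twist into $\Pi_1$ and put $a=cb$. If $m$ lies in $\pi$, then $\pi\otimes b$ has base change $\Pi_1a\boxplus\Pi_2b$. Call a quantity \emph{separated} if it is a function of $(\Phi,a)$ times a function of $(\Phi,b)$. We use four known results.

(a) The Ichino--Ikeda formula \cite[\S1.1]{BCZ22}. For an everywhere tempered $\pi'\otimes\pi$, take a vector in it and a vector in its contragredient. The product of their periods is
\[
\frac{L(1/2,\pi'\times\pi)}{L(1,\pi',\mathrm{Ad})L(1,\pi,\mathrm{Ad})}
\]
times the product of the normalized local integrals of their matrix coefficient. This holds up to a constant which depends only on the measures and on the number of cuspidal summands.

(b) At a split prime, pair Whittaker models by integrating over the mirabolic subgroup modulo $N$. Then the integral of a matrix coefficient is a constant times the product of the two integrals $Z$ \cite[Proposition 4.10]{Zh14}.

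(c) For unitary principal series with characters $\nu',\nu$, and Whittaker functions given by Jacquet integrals, \cite[\S1.4]{LLSS} gives
\[
\int_{\GL_n}f'(\xi^{-1}g)f(g)\,dg=\pm\prod_{i+j\le n+1}\gamma(\tfrac12,\nu'_i\nu_j,\psi_p)\cdot Z(W_{f'},W_f).
\]

(d) Jacquet integrals carry the pairing $\int_{\bar B\backslash\GL_n}$ to a constant multiple of the pairing in (b) \cite[Appendix A]{FLO12}. Put $\widetilde W(g)=W(w_0\,{}^tg^{-1})$ and $f^\vee(g)=\int_Nf(u\,{}^tg^{-1})\,du$, the latter by analytic continuation. Then $\widetilde W_f=\pm\prod_{i<j}\gamma(0,\nu_j/\nu_i,\psi_p)\,W_{f^\vee}$ by \cite{Sh84}.

The signs in (c) and (d) are values of characters at $-1$. They do not depend on $a,b$, since $p$ is odd.

Identify the form $\varphi$ of \eqref{shape} with a tensor product whose components are $v_{\rm ns}$, the function $W_{f_0}$ at $p$, some Whittaker functions $W_q$ at $Q$, and normalized spherical functions elsewhere. Write the bilinear form $\int\varphi_1\cdot(\varphi_2\circ\theta)$ on $\pi$ as $h_0$ times a product of local forms. At $p$ and $Q$ we take the local form which pairs $W_1$ with $\widetilde W_2$ as in (b). At the other split primes we normalize it to be $1$ on the spherical vector. At the non-split places we fix it once and for all. Twisting by $b$ changes $h_0$ only by a function of $b$.

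Apply (a) to the integrand of Lemma \ref{compare} and to its image under $\theta$. The two have the same period. The factors on the right side are as follows.
\begin{itemize}
\item The factor at the non-split places, including infinity, is independent of $a,b$.
\item The central $L$-value is separated, and so are its local $L$- and $\gamma$-factors. By (b) and the local functional equation, each split local integral is a separated quantity times $Z^2$.
\item At a split prime outside $Q\cup\{p\}$, the integral $Z$ is the local $L$-factor, by the definition of the essential vector.
\item At $q\in Q$ it is a constant times $W_q(1)$, by \eqref{howe}.
\item At $p$, the left side of (c) for $(\xi f'_r,f_r)$ equals $\vol(K_r)$. So $Z/\vol(K_r)$ is separated.
\end{itemize}
This proves the first assertion, with $h(m)=h_0\prod_qW_q(1)^2/L^{(pQ)}(1,\pi,\mathrm{Ad})$.

Let $Q=\emptyset$. The Asai factors of $L(1,\pi,\mathrm{Ad})$ do not depend on $c$, and the remaining factor is $L(1,\Pi_1c\times\Pi_2^\vee)$. For large $r$ we have $\int f_rf_0^\vee=\vol(N_r)\vol(N_0)$. So Lemma \ref{compare} and (d) show that $(m,m)$ is a constant times $h_0\mathcal E_p(c)$. The second assertion follows.
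\end{proof}

\section{Non-vanishing of the periods}\label{sNV}

\begin{thm}\label{nonvan}
Let $m\ne0$ be an $\Fb$-valued ordinary form on $G$ with $U_ym=\bar\chi(y)m$ for all dominant $y$. There are an $\Fb$-valued ordinary form $\Phi$ on $G'$ of trivial weight and neat level, and a subgroup $K_1^p$ of that level, such that $P(\Phi,m)\ne0$.
\end{thm}

\begin{proof}
Let $\mathcal Z$ be the affine variety of \emph{frames}, that is, ordered decompositions of the hermitian space of $G'$ into orthogonal lines. The set $\mathcal Z(\mathbb R)$ is compact, so $\mathcal Z(\Q)$ meets compact subsets of $\mathcal Z(\A_f)$ in finite sets. A frame $\zeta\in\mathcal Z(\Q_p)$ is a decomposition of $\Q_p^{n+1}$ into lines $L_1,\dots,L_{n+1}$. For $w\in S_{n+1}$ let $\zeta^w$ be the flag of the spaces $L_{w(1)}\oplus\dots\oplus L_{w(i)}$.

\emph{Step 1: Poincar\'e series.} Let $\mathbf 1_r$ be the characteristic function of $N'_r\bar B'$ in the flag variety, and put
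\[
\mathcal A_r(\zeta)=\sum_w\mathrm{sgn}(w)\,\mathbf 1_r(\zeta^w).
\]
We claim that $\mathcal A_r$ has compact support. It is a translate of $\mathcal A_0$, and $\mathbf 1_0$ depends only on the reduction of a flag modulo $p$. The frames whose reductions $\bar L_j$ span $\mathbb F_p^{n+1}$ form a compact set. Suppose instead that they span a proper subspace $H$. For a non-empty proper set of indices $I$, let $\bar L_I$ be the reduction of $\bigoplus_{j\in I}L_j$. Then
\[
\bar L_I\supset\sum_{j\in I}\bar L_j\subset H.
\]
So $I\mapsto\bar L_I$ is a null-homotopic map to the Tits building of $\mathbb F_p^{n+1}$. The cycle $\sum_w\mathrm{sgn}(w)\bar\zeta^w$ is therefore a boundary in top degree, hence zero. This proves the claim.

Let $f\in C_c^\infty(\mathcal Z(\A_f^p),\Fb)$. Let $\beta$ be a smooth $\Fb$-valued character of $\mathrm U(1)(\Q)\backslash\mathrm U(1)(\A_f)$ which is unramified at $p$. Put
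\[
\Phi(g)=\beta(\det g)\sum_{\zeta\in\mathcal Z(\Q)}\mathcal A_0(g_p^{-1}\zeta)\,f((g^p)^{-1}\zeta).
\]
The function $\mathbf 1_0$ is fixed by $B'(\Z_p)$ and by $U_{z'}$. Hence $\Phi$ is ordinary of trivial weight, and $\Phi_r$ is given by the same formula with $\mathcal A_r$. As $\Phi_r$ is $I'_r$-invariant for all $r\ge1$, the period is computed by the sum at any level $r$ which is large in terms of $m$ alone. Fix such an $r$.

\emph{Step 2: choice of a frame.} Suppose that all flags $\zeta^w$ lie in the open $\bar B$-orbit, and write $\zeta^w=b_w\xi\bar B'$ with $b_w\in\bar B(\Q_p)$. For a subspace of dimension $i\le n$, consider the ratio of its Pl\"ucker coordinates of indices $\{1,\dots,i\}$ and $\{1,\dots,i-1,n+1\}$. An element of $\bar B$ multiplies this ratio by its $i$-th diagonal entry.

Take $L_j$ spanned by $(p^j,p^{2j},\dots,p^{nj},1)$. By Vandermonde's formula the ratio for $\bigoplus_{j\in I}L_j$ is $\pm\prod_{j\in I}p^j$. So for a sufficiently near frame in general position,
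\[
v_p(\det b_w)=\text{const}+\sum_j(n+1-j)\,w(j),
\]
and this is minimal only for $w=1$. By weak approximation we can choose such a frame $\zeta_0\in\mathcal Z(\Q)$, in which moreover every component of $\mathbf e$ is non-zero. Then
\begin{equation}\label{alt}
\sum_w\mathrm{sgn}(w)\,\beta(\det b_w)\,\bar\chi(b_w)
\end{equation}
is a non-zero Laurent polynomial in $\beta_p(p)$. The prime $\p$ is finitely decomposed in the anticyclotomic $\Z_\ell$-extension for $\ell\ne p$, so $\beta_p(p)$ takes infinitely many values. Choose $\beta$ such that \eqref{alt} is non-zero.

\emph{Step 3: the local sum.} Consider the function on $Y$ given by the finite sum
\[
m^*=\sum_{g\in\GL_n(\Q_p)/K_r}\beta(\det g)\,\mathcal A_r(\xi^{-1}g^{-1}\zeta_0)\,g\,m_r.
\]
By \cite[Theorem 4.4.6]{Em10} there is a $\GL_n(\Q_p)$-map from the unnormalized induction $\mathrm{Ind}_{\bar B}\bar\chi$ to the functions on $Y$ which sends $f_r$ to $m_r$. By (iii) we have $\bar\chi_i\ne\bar\chi_{i+1}$, so this induction is irreducible \cite{Ol06} and the map is injective.

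Evaluate the preimage of $m^*$ at $1$. The term $(g,w)$ is non-zero exactly when $g^{-1}(\bar B,\zeta_0^w)\in K_r(\bar B,\xi\bar B')$, that is, when $g\in b_wK_r$. So the value is \eqref{alt}, and $m^*\ne0$. By weak approximation, $m^*(x)\ne0$ for some $x\in G(\A_f^p)$.

\emph{Step 4: isolating one orbit.} The norms of the components of $\mathbf e$ define a $G$-invariant map from $\mathcal Z$ to affine space. On the fibre through $\zeta_0$, these components form an orthogonal basis with prescribed norms and sum $\mathbf e$. So this closed fibre is a trivial $G$-torsor.

Choose $K_1^p$ fixing $m$, inside a neat level of $G'$ on which $\beta\circ\det$ is trivial. Let $f$ be the characteristic function of $K_1^pU$, where $U$ is a small compact open neighbourhood of $x^{-1}\zeta_0$. Only finitely many rational fibres can contribute to $P(\Phi,m)$. For $U$ small enough only the fibre of $\zeta_0$ does, and on it $f$ is the characteristic function of $K_1^px^{-1}\zeta_0$. Unfolding the sum over $G(\Q)$ gives $P(\Phi,m)=\beta(\det x\xi)\,m^*(x)\ne0$.
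\end{proof}

\begin{cor}\label{tests}
There is a finite set $\mathcal T$ of test forms with the following property. Let $c_0$ be any point of $\La$, and let $m\ne0$ be a $\lambda_\emptyset$-eigenvector in the fibre of $M$ at $c_0$. Then $P(\Phi,m)\ne0$ for some $\Phi\in\mathcal T$.
\end{cor}

\begin{proof}
The forms of level $K^p$ in Theorem \ref{nonvan} make up a finite-dimensional space. So finitely many mod $p$ forms on $G'$ detect all of them. Lift these to ordinary forms of weight $\mu'\epsilon$, where $\epsilon$ has finite order and pairwise distinct components, and $\mu'\epsilon$ is residually trivial. After scaling, $m$ has non-zero reduction, so one of the lifts has a non-zero period with $m$.

Decompose the lifts according to the automorphic representations $\pi'$. By the choice of $\epsilon$, each $\pi'_p$ is an irreducible regular principal series. Hence $\pi'$ is generic by (U1), and the components have the shape \eqref{shape}. Write each component as a sum of pure tensors.

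At a split prime $v\ne p$ we may average over $\GL_n(\Z_v)$. The $\GL_n(\Z_v)$-invariants of $\pi'_v$ are generated by the essential vector under the spherical Hecke algebra of $\GL_n$ \cite{JPSS81}, and $m$ is an eigenvector of this algebra. So we may replace the component at $v$ by the essential vector.
\end{proof}

\section{Discriminant and Rankin--Selberg $L$-values}\label{sL}

We regard periods as functions of $a=cb$ and $b$. Two functions of the form $h(a/b)A(a)B(b)$ with the same $h$, say $\mathcal P$ and $\mathcal P'$, satisfy
\begin{multline}\label{cross}
\mathcal P(a\zeta,b\zeta)\,\mathcal P(a'\zeta,b'\zeta)\,\mathcal P'(a,b')\,\mathcal P'(a',b)\\
=\mathcal P(a\zeta,b'\zeta)\,\mathcal P(a'\zeta,b\zeta)\,\mathcal P'(a,b)\,\mathcal P'(a',b').
\end{multline}
If $\mathcal P$ and $\mathcal P'$ are power series, then this holds identically as soon as it holds at characters of finite order.

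\begin{lem}\label{sep}
Let $R$ be $\OO$ or $\OO[[t]]$. Let $(P_\Phi)$ be a family of non-zero elements of $R[[\Gamma\times\Gamma]]$ such that every pair of squares $P_\Phi^2,P_{\Phi'}^2$ satisfies \eqref{cross}.
\begin{enumerate}
\item[\rm(1)] There is $\kappa\in R[[\Gamma]]$ such that $P_\Phi=\kappa(a/b)A(a)B(b)U(a,b)$, where $A,B\in R[[\Gamma]]$ and the unit $U$ depend on $\Phi$.
\item[\rm(2)] Let $R=\OO[[t]]$, and expand the $P_\Phi(cb,b)$ as series in $b$. Their coefficients generate an ideal of $\La[[t]]$ which is principal locally at every point $(c_0,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
All the rings involved are factorial, and a prime element stays prime when variables are added. Write $P_\Phi=A(a)B(b)H_\Phi(a,b)$, where no prime factor of $H_\Phi$ is associate to a series in $a$ alone or in $b$ alone. The squares of the $H_\Phi$ satisfy \eqref{cross}.

Let $\pi$ be a prime factor of $H_\Phi$. Then $\pi(a\zeta,b\zeta)$ cannot divide the first, second or fourth factor on the right of \eqref{cross}. Otherwise, setting $a'=b'=\zeta=1$ would show that $\pi$ is associate to a series in one variable. Hence $H_\Phi(a\zeta,b\zeta)$ divides $H_{\Phi'}(a,b)$. By symmetry the quotient is a unit at $\zeta=1$, so it is a unit. Setting $\zeta=1/b$ gives (1).

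For (2), remove from $A$ and $B$ the largest powers of $t$ dividing them. What remains of $A(cb)B(b)U$ is a non-zero series in $b$ at $(c_0,0)$. So the coefficients of $P_\Phi$ generate locally an ideal of the form $(t^j\kappa)$, and a sum of such ideals is principal.
\end{proof}

\begin{thm}\label{main1}
Assume {\rm(i)--(iii)}. There are $h_1\in\breve\La^\times$ and $\Omega\in\C^\times$ such that $\mathcal L=\eta/h_1$ satisfies $\mathcal L(c)=C(c)/\Omega$ for all $c$ of finite order.
\end{thm}

\begin{proof}
Put $h(c)=\eta(c)/C(c)\ne0$. By Proposition \ref{II}, Lemma \ref{sep} applies to the non-zero series $P_\Phi(\phi)$ with $\Phi\in\mathcal T$. By Corollary \ref{tests} there is at least one, and $\kappa$ vanishes at no point of $\La$. So $\kappa$ is a power of $\varpi$ times a unit. For such a $\Phi$ we get
\begin{equation}\label{ABU}
P_\Phi(\phi)^2=A(a)B(b)U(a,b)
\end{equation}
with non-zero $A,B\in\La$ and a unit $U$.

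Let $u,v$ have finite order. Compare \eqref{ABU} with Proposition \ref{II}. Since $A$ and $B$ have finitely many zeros,
\[
\frac{h(uv)h(1)}{h(u)h(v)}=\frac{U(u\zeta,\zeta/v)\,U(\zeta,\zeta)}{U(u\zeta,\zeta)\,U(\zeta,\zeta/v)}
\]
for almost all $\zeta$ of finite order. The right side is a power series in $\zeta$, so it is constant. Call its value $\mathsf c(u,v)$. Thus $\mathsf c$ is a power series, and it is a normalized symmetric $2$-cocycle of $\widehat{\mathbb G}_m$ with values in $\widehat{\mathbb G}_m$.

This cocycle defines a commutative formal group which is an extension of $\widehat{\mathbb G}_m$ by itself. Its $p$-divisible group has \'etale Cartier dual, so the extension splits over $\breve\OO$. Hence $\mathsf c$ is the coboundary of a unit $h_1\in\breve\La$ with $h_1(1)=1$.

Now $h/(h(1)h_1)$ is a character of the group of finite order characters of $\Gamma$. It is therefore given by an element of $\Gamma$, which we absorb into $h_1$. Then $\eta(c)/h_1(c)=h(1)C(c)$.
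\end{proof}

\section{Congruences and Selmer groups}

From now on we assume (iv). For an $R_Q$-module $D$ define $\Sel_Q(D)$ by \eqref{sel}, with $S\cup Q$ in place of $S$ and with $G_F$ acting on $D$ through $\Psi_Q$. It is the first cohomology group of $\mathcal C_Q\otimes D$, where $\mathcal C_Q$ is the Selmer complex \cite{Ne06}
\[
\mathrm{Cone}\Big(R\Gamma(G_{F,S\cup Q},T\otimes R_Q)\to\bigoplus_{v\mid p}R\Gamma(F_v,T_v^-\otimes R_Q)\Big)[-1].
\]
Indeed $H^0(F_v,\bar T_v^-)=0$ by (iii).

By (iii) we also have $H^0(F,\bar T)=H^0(F,\bar T^*(1))=0$. By Poitou--Tate duality, the map
\begin{equation}\label{PT}
H^2(G_{F,S\cup Q},\bar T)\to\bigoplus_{v\mid S\cup Q}H^2(F_v,\bar T)
\end{equation}
is then surjective. So the perfect complex $\mathcal C_Q$ has amplitude $[1,2]$. The conjugate of $V$ is $V^*$, so the ranks of $T_\p^-$ and $T_{\bar\p}^-$ add up to $n_1n_2$, and the Euler characteristic is $0$. Hence $\mathcal C_Q$ is represented by a square matrix. We denote its determinant by $f_Q\in R_Q$. The transpose of the matrix for $Q=\emptyset$ presents $\mathcal X$. So $\mathcal X$ is torsion if and only if $f=f_\emptyset$ is non-zero, and then $f$ generates $\mathrm{char}_\La(\mathcal X)$.

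Every representation occurring in $M_Q$ at a classical point is generic. Indeed, a non-cuspidal summand of its base change would force $\bar\rho_1\simeq\bar\rho_2(\pm1)$, contrary to (iii).

\begin{pro}\label{D}
There are an integer $C_0$, depending on $Q$ only through $\#Q$, and an endomorphism $D_Q$ of $M_Q$ with the following property. At a classical point, $D_Q$ is zero if $\vartheta=0$. Otherwise it is $(p\vartheta)^{C_0}f_Q$ times the orthogonal projector onto the endoscopic line.
\end{pro}

\begin{proof}
By \cite{BC11}, $\rho_1\Psi_Q\oplus\rho_2$ extends to a representation of $G_\Q$ with values in the group $\mathcal G_n$ of \cite[\S2.1]{CHT08}. Its reduction is Schur. Let $\mathcal R$ be the universal $R_Q$-algebra for deformations $\rho$ of this reduction which have the same multiplier, are unramified outside $S\cup Q$, and satisfy two local conditions.
\begin{itemize}
\item At $\p$, there is a stable full flag whose characters lift $\bar\delta_1,\dots,\bar\delta_n$, in this order, and agree on inertia with those of $\rho_1\Psi_Q\oplus\rho_2$.
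\item For $q\in Q$ and $g\in G_\q$, we have $\tr\rho\big(g(\sigma_\q-1)(\sigma_\q-1-\vartheta)\big)=0$.
\end{itemize}
The first condition is closed because the $\bar\delta_i$ are distinct. Every representation occurring in $M_Q$ at a classical point gives a point of $\mathcal R$, by \cite[\S2]{Ge19} at $\p$ and by local-global compatibility at $Q$.

Conjugation by $\mathrm{diag}(1_{n_1},-1_{n_2})$ defines an involution of $\mathcal R$. Its fixed ring $\mathcal R^+$ is topologically generated by the coefficients of characteristic polynomials \cite[Proposition 3.2]{ANT20}. (The proof given there is group-theoretic, and does not use that the primes of $S$ split.) Hence $\mathcal R^+$ acts on $M_Q$ through the Hecke algebra.

Let $I$ be the kernel of the map $\mathcal R\to R_Q$ given by $\rho_1\Psi_Q\oplus\rho_2$. The module $\Hom(I/I^2,D)$ classifies first order deformations, and it splits into an odd and an even part. The trace condition is empty on the odd part. By Shapiro's lemma the odd part is therefore $\Sel_Q(D)$, and the odd part of $I/I^2$ has Fitting ideal $(f_Q)$.

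The even part consists of pairs of deformations of $\rho_1\Psi_Q$ and $\rho_2$. \emph{We suppose from now on that $\bar\rho_1$ and $\bar\rho_2$ each have simple Frobenius eigenvalues at the places $\q$}; this will hold for all the sets $Q$ that we use, and the proposition is asserted only for such sets. Such a pair of deformations is then a sum of characters on $G_\q$. Write them as $\alpha_j(1+d_j)$ with $d_j:G_\q\to D$, the indices $j\le n_1$ belonging to $\rho_1$. The trace condition says that
\[
\vartheta\Big((1+\vartheta)\sum_{j\le n_1}\alpha_j(g)d_j(\sigma_\q)-\sum_{j>n_1}\alpha_j(g)d_j(\sigma_\q)\Big)=0
\]
for all $g\in R_Q[G_\q]$. Take for $g$ a polynomial in Frobenius times $\sigma_\q-1$, or times $\sigma_\q-1-\vartheta$. This gives $\vartheta^2d_j(\sigma_\q)=0$ for all $j$. So $\vartheta^2$ times an even class is unramified at $Q$.

The even classes unramified at $Q$ form $\Hom_\OO(\mathcal N_1\oplus\mathcal N_2,D)$. Here $\mathcal N_l$ is the cotangent module at $\rho_l$ of the ordinary polarized deformation ring of $\bar\rho_l$ of fixed weight. Ordinary deformations of fixed regular weight are de Rham, so by purity $\Hom(\mathcal N_l,E)\subset H^1_f(\Q,\mathrm{ad}\,\rho_l)$. By \cite[Theorem 1]{Th22} this group vanishes when $\rho_l|_{G_{F(\mu_{p^\infty})}}$ is irreducible, which follows from (iv). Thus the $\mathcal N_l$ are finite.

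The number of generators of $I/I^2$ is bounded in terms of $\#Q$. So its Fitting ideal contains $(p\vartheta)^{C_1}f_Q$, with $C_1$ depending only on $\#Q$. Lift this element to $\mathrm{Fitt}_{\mathcal R}(I)\subset\mathrm{Ann}(I)$ and average it under the involution. We obtain a Hecke operator. At a classical point it acts by $(p\vartheta)^{C_1}f_Q$ on the $\lambda_Q$-eigenspace and by $0$ on the other eigenspaces. Multiply it by $e$ and by a fixed power of $p\vartheta$.
\end{proof}

\begin{cor}\label{easy}
The discriminant $\eta$ divides $p^{C_0}f$.
\end{cor}

\begin{proof}
For $m\in M$ we have $p^{C_0}f\cdot(\phi,m)=(\phi,D_\emptyset m)\in\eta\La$. By Lemma \ref{perfect} the elements $(\phi,m)$ have no common factor.
\end{proof}

\section{The main conjecture}\label{sMC}

We now assume (v) as well. Fix a point $c_0:\La\to\OO$, put $V_0=V\otimes c_0$, and let $\mathcal H\subset H^1(F,V_0)$ be its Selmer group. Put $s=\dim\mathcal H$. We suppose that $s>0$, which is equivalent to $f(c_0)=0$.

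Let $\mathcal H^*\subset H^1(F,V_0^*(1))$ be the dual Selmer group. It also has dimension $s$, by the Greenberg--Wiles formula. Indeed, the local terms at the non-split primes vanish by purity, and by (iii) those above $p$ cancel the term at infinity.

\subsection{Choice of the auxiliary primes}
Let $G_0\subset G_F$ be the common kernel of $\rho_1$, $\rho_2$, $\varepsilon$ and $[\,\cdot\,]$. Write $\bar g$ for the conjugate of $g$ by a fixed complex conjugation. For $g\in G_0\tau$, classes $\upsilon\in\mathcal H$ and $\upsilon^*\in\mathcal H^*$ have well-defined values at $g$ in the lines $V_0/(\tau-1)$ and $V_0^*(1)/(\tau-1)$. These lines are in duality. The same holds for $\bar g$.

\begin{lem}\label{choice}
There are $h_1,\dots,h_s\in G_0$ such that, with $g_i=h_i\tau$, both pairings
\[
\sum_{i=1}^s\Big(\langle\upsilon(g_i),\upsilon^*(g_i)\rangle\pm\langle\upsilon(\bar g_i),\upsilon^*(\bar g_i)\rangle\Big)
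\]
between $\mathcal H$ and $\mathcal H^*$ are non-degenerate.
\end{lem}

\begin{proof}
The restriction of $V_0$ to $G_{F_\infty(\mu_{p^\infty})}$ has infinite image and is not self-dual. Otherwise the simple eigenvalue $1$ of $\tau$ would persist near $\tau$, contrary to (v). Comparing determinants as well, we see that $V_0$, $V_0^*(1)$ and their conjugates $V_0^*$, $V_0(1)$ are pairwise non-isomorphic. They are absolutely irreducible by (iv).

The Lie algebra of $G_F/G_0$ is reductive. It acts on these four representations semisimply and without invariants. So their $H^1(G_F/G_0,\cdot)$ vanishes, and restriction of classes to $G_0$ is injective.

Hence evaluation of all the classes at $h$ and $\bar h$ defines a homomorphism from $G_0$ to a sum of four $\Hom$ spaces, whose image spans that sum. Being a subgroup, the image is Zariski dense. The required condition on $(h_i)$ is Zariski open and non-empty.
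\end{proof}

Let $\tau'\in G_{F(\mu_{p^\infty})}$ be close to $\tau$. Let $1+\E\in\La$ be the eigenvalue of $\tau'$ on $T\otimes\La$ which is residually $1$. By the Chebotarev theorem, choose for each $d$ a set $Q_d=\{q_1,\dots,q_s\}$ as in \S\ref{aux}, such that the arithmetic Frobenius of $\q_i$ tends to $h_i\tau'$ in $G_{F,S}$.

Put $\La_\infty=\La[[t]]$, with maximal ideal $\m$. For fixed $j$ and large $d$, the ring $\La_\infty/\m^j$ is a quotient of $R_{Q_d}$. All limits in $d$ are taken along a fixed non-principal ultrafilter. Put $f_\infty=\lim f_{Q_d}\in\La_\infty$. It depends on $\tau'$.

\begin{lem}\label{matrix}
With a suitable normalization of the $f_{Q_d}$, the following hold.
\begin{enumerate}
\item[\rm(1)] The restriction $f_\infty|_{t=0}$ is $\E^{2s}f$ times a unit, and $t^s$ divides $f_\infty(c_0,t)$.
\item[\rm(2)] There are matrices $A,x,y$ over $\La_\infty$, of size bounded independently of $\tau'$, where $x$ and $y$ have $2s$ rows, such that
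\[
f_\infty=\det\begin{pmatrix}A\\ \E y-tx\end{pmatrix}.
\]
\item[\rm(3)] Let $(A^*,x^*,y^*)$ be a limit of these matrices as $\tau'\to\tau$, and put
\[
\Xi(c,u)=\det\begin{pmatrix}A^*\\ y^*-ux^*\end{pmatrix}(c,0).
\]
Then $\Xi(c_0,u)$ vanishes to order exactly $s$ at $u=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At $t=0$, the cone of $\mathcal C_\emptyset\to\mathcal C_Q$ is, up to a shift, the sum over the $2s$ places $v\mid Q$ of the complexes given by $\mathrm{Frob}_v-1$ on $T(-1)\otimes\La$. Each determinant tends to $\E$ times a unit. Moreover $\mathcal H$ lies in the Selmer group of level $Q$. So the matrix of $\mathcal C_Q$ has corank at least $s$ at $(c_0,0)$, and this persists in the limit.

(2) Represent $\mathcal C_Q$ by a minimal complex $C^1\to C^2$. Its rank exceeds that for $Q=\emptyset$ by at most $2s$. Let $v\mid Q$. Only the eigenline of $T$ on which Frobenius is residually $1$ contributes to the local cohomology. Let $\mathsf f,\mathsf s\in R_Q$ be the scalars by which arithmetic Frobenius and $\sigma_v$ act on it. The local complex is $R_Q\to R_Q^2\to R_Q$. The middle coordinates $(x_v,y_v)$ are the values of a cocycle at Frobenius and at $\sigma_v$, and the second map is
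\[
\big(\mathsf f-(1+\mathsf s+\dots+\mathsf s^{q-1})\big)y_v-(\mathsf s^q-1)x_v .
\]

Realize the localization maps as chain maps, so that $x_v,y_v$ become linear forms on $C^1$. By \eqref{PT}, the map $C^2\to R_Q^{2s}$ is surjective. So in a suitable basis the $2s$ displayed forms are rows of the matrix of $\mathcal C_Q$. Let $A$ be the limit of the remaining rows.

In the limit, the row at $v$ becomes $(\mathsf f-1)y_v-\vartheta x_v$. Modulo $t$, the scalar $\mathsf f$ is $1+\E$ for $v=\q_i$ and $(1+\E)^{-1}$ for $v=\bar\q_i$. After scaling by a unit, the row is therefore $\E y_v-tx'_v$. Modulo $(\E,t)$, the form $x_v'$ is $\pm h_Fx_v$ plus a multiple of $y_v$, with one sign for all the $\q_i$ and one for all the $\bar\q_i$. Take $x=(x'_v)$ and $y=(y_v)$.

(3) Specialize at $(c_0,0)$, and put $\mathbf B=\binom{A^*}{y^*}$ and $\mathbf X=\binom0{x^*}$. It is enough to show that $\dim\ker\mathbf B=s$, and that $\mathbf X$ induces an injection $\ker\mathbf B\to\mathrm{coker}\,\mathbf B$ over $E$.

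Modulo any $p^j$, these matrices come from a set $Q$ whose Frobenius elements are as close to the $g_i$ as we wish. Modulo $p^j$, the kernel of $A^*$ is then $\Sel_Q(\OO/p^j)$ and that of $\mathbf B$ is $\Sel(\OO/p^j)$. Passing to the limit in $j$ along an ultrafilter, we identify $\ker\mathbf B$ with $\mathcal H$.

Suppose that $\upsilon\in\ker\mathbf B$ and $\mathbf X\upsilon=\mathbf B\upsilon'$, with $\upsilon,\upsilon'$ integral. Modulo $p^j$, the vector $\upsilon'$ is a class in $\Sel_Q(\OO/p^j)$ with $\upsilon'(\sigma_v)=\pm h_F\upsilon(\mathrm{Frob}_v)$. Apply the global reciprocity law to $\upsilon'$ and to a sufficiently divisible integral class $\upsilon^*\in\mathcal H^*$. Only the places above $Q$ contribute, and the term at $v$ is $\langle\upsilon'(\sigma_v),\upsilon^*(\mathrm{Frob}_v)\rangle$ up to a universal sign. Letting $j\to\infty$, we find that $\upsilon$ is in the kernel of one of the pairings of Lemma \ref{choice}. So $\upsilon=0$.
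\end{proof}

\subsection{Old forms}
The module $M_Q/t$ consists of forms of parahoric level at $Q$. Let $\tr:M_Q/t\to M$ be the trace. For $q\in Q$, the Bernstein algebra
\[
\mathcal B_q=\La[X_1^{\pm1},\dots,X_n^{\pm1}]^{S_{n_1}\times S_{n_2}}
\]
acts on $M_Q/t$, compatibly with the Iwahori and spherical Hecke algebras \cite[\S2]{Th22}. We scale the $X_i$ so that they correspond to eigenvalues of geometric Frobenius. Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be these eigenvalues on $\rho_1[\,\cdot\,]\oplus\rho_2$, with those of $\rho_1$ first. Put
\[
\mathsf F_q=\prod_{i\le n_1<j}(X_i-\alpha_j)\in\mathcal B_q,\qquad\Res=\prod_{q\in Q}\mathsf F_q(\alpha).
\]
In the limit over $d$, the resultant $\Res$ becomes $\E^s$ times a unit.

The algebra $\mathcal B_q$ is generated by the inverse of $[\PP_qy_q\PP_q]$ and by the operators $[\PP_qy\PP_q]$ for dominant diagonal $y$ with $q$-power entries. The latter also act on $M_Q$. On the endoscopic line they act through the Jacquet module, by eigenvalues which lie in $R_Q$ and which at $t=0$ are given by $X=\alpha$. By Proposition \ref{D}, they act on the image of $D_Q$ by these eigenvalues.

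\begin{lem}\label{old}
Let $\La'$ be a quotient of $\La/p^d$. Let $m\in(M_Q/t)\otimes\La'$ be a vector on which each $\mathcal B_q$ acts by $X=\alpha$. Then, up to units,
\begin{enumerate}
\item[\rm(1)] $\Res\cdot m=\prod_q\mathsf F_q\cdot\tr m$;
\item[\rm(2)] $\Res\cdot(m,m)=\Res\cdot(\tr m,\tr m)$;
\item[\rm(3)] $\Res\cdot P_\Phi(m)=H_\Phi\cdot P_\Phi(\tr m)$ for $\Phi\in\mathcal T$.
\end{enumerate}
Here $H_\Phi\in\La[[\Gamma]]$ interpolates $\prod_qL(1/2,\pi'_q\times(\Pi_1cb\boxplus\Pi_2b)_\q)^{-1}$.
\end{lem}

\begin{proof}
We write the proof for one prime $q$; the operators at different primes commute. Since $q=1$ in $\La'$, the Iwahori--Hecke algebra is the group algebra of $\Z^n\rtimes S_n$, and $\tr m=\sum wm$ with $w$ running over $S_n/(S_{n_1}\times S_{n_2})$. For a non-trivial coset, $w^{-1}\mathsf F_q$ contains a factor $\prod_{j>n_1}(X_i-\alpha_j)$ with $i>n_1$, and this factor kills $m$. This gives (1).

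As $\mathsf F_q$ is self-adjoint, (1) gives $\Res\cdot(m,m)=\Res\cdot(m,\tr m)$, with the pairing at level $K_Q$. For $m_0\in M$, the substitution $x\mapsto xy_q$ in the sum defining the pairing gives
\[
(m,m_0)=q^{-n_1n_2}\big(\tr([\PP_qy_q\PP_q]m),m_0\big),
\]
with the pairing at level $K^p$ on the right. The operator $[\PP_qy_q\PP_q]$ acts on $m$ by a unit. This gives (2).

For (3), let $W$ be the normalized spherical Whittaker function with parameters $X$. For $\mathsf F\in\mathcal B_q$ we have
\[
(\mathsf FW)(1)=\partial\mathsf F:=\sum_{w\in S_n/(S_{n_1}\times S_{n_2})}w\Big(\mathsf F\prod_{i\le n_1<j}(1-X_j/X_i)^{-1}\Big).
\]
Indeed, at Iwahori level and for dominant monomials the corresponding identity is the Casselman--Shalika formula. These monomials generate all Laurent polynomials over the symmetric ones.

Let $m_0$ lie in an automorphic representation $\pi$ occurring in $M$ at a classical point, and let $b$ have finite order. The period, normalized by a Haar measure, is a $\GL_n(\Q_q)$-invariant form on $\pi'_q\otimes\pi_qb$. As $\pi$ is generic, this form is proportional to $Z$ \cite{AGRS10}. By \eqref{howe} and the unramified computation of $Z$,
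\[
P_\Phi(\mathsf F_qm_0)=\pm q^{*}P_\Phi\big(\partial\mathsf F_q\cdot L(1/2,\pi'_q\times Xb)^{-1}\cdot m_0\big),
\]
where $q^*$ is a fixed power of $q$. The operator on the right is an integral spherical Hecke operator. So the identity holds on all of $M$. Apply it to $m_0=\tr m$, on which symmetric polynomials act by $X=\alpha$. Since $\partial\mathsf F_q(\alpha)=\prod_{i\le n_1}\alpha_i^{n_2}$ is a unit, (3) follows from (1).
\end{proof}

\subsection{The discriminant in the limit}

\begin{pro}\label{limit}
Suppose that $\tau'$ has non-trivial image in $\Gamma$, that $\E(c_0)\ne0$, and that $f_\infty\neq0$. Then there are $\eta_\infty\in\La_\infty$ and $u_0\in\La$ such that
\[
\eta_\infty\mid(p\vartheta)^{C_0}f_\infty,\qquad\eta_\infty|_{t=0}=\mathrm{unit}\cdot u_0^2\,\E^{2s}\,\eta,\qquad u_0(c_0)\ne0.
\]
The integer $C_0$ does not depend on $\tau'$.
\end{pro}

\begin{proof}
Let $M_\infty$ be the inverse limit over $j$ of the ultraproducts of the modules $M_{Q_d}/\m^j$. Each ultraproduct is flat, hence free, over $\La_\infty/\m^j$. So $M_\infty$ is the completion of a free $\La_\infty$-module, possibly of infinite rank. It is flat, and by the Artin--Rees lemma an element lies in $\mathfrak aM_\infty$ if and only if its coordinates lie in the ideal $\mathfrak a$. The pairings, periods, traces and Hecke operators pass to the limit. So do the identities of Lemma \ref{old}, and the operators $D_{Q_d}$, whose limit we call $D$.

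\emph{Step 1: the divisibility.} Put $\Delta=(p\vartheta)^{C_0}f_\infty$. The traces of the $D_{Q_d}$ tend to $\Delta\ne0$, so $D\ne0$. Choose $m_d\in M_{Q_d}$ such that the $D_{Q_d}m_d$ have a non-zero limit. Divide this limit by the greatest common divisor of its coordinates, and call the result $\phi_\infty$. It is a Hecke eigenvector fixed by $e$. Put $\eta_\infty=(\phi_\infty,\phi_\infty)$.

Let $\mathfrak a$ be the ideal generated by the coordinates of $\phi_\infty$. It lies in no prime of height one. By Lemma \ref{perfect}, it equals $(\phi_\infty,M_\infty)$.

By Proposition \ref{D}, the operator $D$ is self-adjoint and has rank one, and $D^2=\Delta D$. Thus $DM_\infty\subset\La_\infty\phi_\infty$, and
\[
\Delta\cdot(\phi_\infty,m)=(\phi_\infty,Dm)\in\eta_\infty\La_\infty
\]
for all $m$. Hence $\eta_\infty$ divides $\Delta$.

\emph{Step 2: $\phi_\infty$ does not vanish at $(c_0,0)$.} The limit of $H_\Phi$ is a polynomial with constant term $1$ in a non-trivial element of $\Gamma$. So it is non-zero modulo the maximal ideal of $\La$.

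Let $\mathfrak b\subset\mathfrak a$ be generated by the coefficients, with respect to $b$, of the $P_\Phi(\phi_\infty)$ for $\Phi\in\mathcal T$. We claim that $\mathfrak b=\mathfrak a$ locally at $(c_0,0)$. If not, Nakayama's lemma gives a non-zero linear map $\ell:\mathfrak a/\mathfrak b\to\OO$, where $\La_\infty$ acts on $\OO$ through $(c_0,0)$. View $\phi_\infty$ in $\mathfrak aM_\infty=\mathfrak a\otimes M_\infty$, and put $m=(\ell\otimes1)\phi_\infty$. This is a non-zero eigenvector in the fibre at $(c_0,0)$, and $P_\Phi(m)=0$ for all $\Phi\in\mathcal T$.

Since $\E(c_0)\ne0$, Lemma \ref{old}(1) shows that $\tr m\ne0$. By Lemma \ref{old}(3), all the $P_\Phi(\tr m)$ vanish. This contradicts Corollary \ref{tests}, and proves the claim.

By Proposition \ref{II}, the squares of the $P_\Phi(D_{Q_d}m_d)$ satisfy \eqref{cross}. That identity passes to the limit, and it is preserved on dividing by a common series in $(c,t)$. By Lemma \ref{sep}(2), the ideal $\mathfrak b$ is principal locally at $(c_0,0)$. So $\mathfrak a$ is principal there, and is therefore the unit ideal there.

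\emph{Step 3: restriction to $t=0$.} Let $m=\phi_\infty|_{t=0}$. By the definition of $\phi$, we have $\tr m=u_1\phi$ for some $u_1\in\La$. Step 2 and Lemma \ref{old}(1) give $u_1(c_0)\ne0$. Lemma \ref{old}(2) shows that $\eta_\infty|_{t=0}$ is $u_1^2\eta$ times a unit.

By Lemma \ref{old}(3), $\E^s$ divides $u_1H_\Phi P_\Phi(\phi)$. Choose $\Phi$ as in \eqref{ABU}. Then no prime of $\La$ other than $\varpi$ divides $H_\Phi P_\Phi(\phi)$. Moreover $\varpi\nmid\E$, since $\tau'$ is non-trivial in $\Gamma$. So $u_0=u_1/\E^s$ lies in $\La$.
\end{proof}

\subsection{Conclusion}

\begin{thm}\label{main2}
Assume {\rm(i)--(v)}. Then $f\ne0$, and $f$ and $\eta$ generate the same ideal of $\La[1/p]$.
\end{thm}

\begin{proof}
Let $c_0$ be a point with $f(c_0)=0$, and keep the notation above. Let $\mathcal D$ be a closed disc of characters around $c_0$.

By (v), there are elements of $G_{F_\infty(\mu_{p^\infty})}$ tending to $\tau$ for which $\E$ is a non-zero constant. Multiply each by an element of $G_{F(\mu_{p^\infty})}$ which is non-trivial in $\Gamma$ and sufficiently close to $1$. We obtain a sequence $\tau'\to\tau$, non-trivial in $\Gamma$, such that $\E_0=\E(c_0)$ is non-zero and tends to $0$, and $\E/\E_0\to1$ uniformly on $\mathcal D$.

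Pass to a subsequence along which the matrices of Lemma \ref{matrix} converge. Then
\begin{equation}\label{scale}
\E_0^{-2s}f_\infty(c,\E_0u)\longrightarrow\Xi(c,u)
\end{equation}
uniformly for $c\in\mathcal D$ and $|u|\le1$. In particular $f_\infty\ne0$ far enough along the sequence, and Proposition \ref{limit} applies. As $t\nmid\eta_\infty$, there is $g\in\La_\infty$ with
\begin{equation}\label{quot}
(p\vartheta/t)^{C_0}f_\infty=\eta_\infty\,g.
\end{equation}

We first show that $\eta(c_0)=0$. Suppose not. Then $\eta_\infty(c_0,0)\ne0$. Since $t^s$ divides $f_\infty(c_0,t)$, it divides $g(c_0,t)$. Compare the coefficients of $t^s$ in \eqref{quot} at $c_0$. On the right, the absolute value is at most $|\E_0|^{2s}$. On the left it is at least a fixed positive multiple of $|\E_0|^s$, by \eqref{scale} and Lemma \ref{matrix}(3). This is impossible, because $s>0$ and $\E_0\to0$. So every zero of $f$ is a zero of $\eta$, and in particular $f\ne0$.

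Now put $t=0$ in \eqref{quot} and cancel $\E^{2s}$. This gives
\[
(ph_F)^{C_0}f=\mathrm{unit}\cdot u_0^2\,\eta\cdot g|_{t=0}.
\]
Suppose that $f$ vanishes at $c_0$ to higher order than $\eta$. Then $g(c_0,0)=0$. By compactness we may assume that the $g$ converge to some $g^*\in\La_\infty$. Then $g^*(c_0,0)=0$. Moreover $g^*|_{t=0}$ divides $(ph_F)^{C_0}f$, so it is not identically zero.

Choose $u\in\OO$ with $\Xi(c_0,u)\ne0$, and shrink $\mathcal D$ so that $\Xi(\cdot,u)$ has no zero on it. By \eqref{scale} and \eqref{quot}, the function $g(\cdot,\E_0u)$ eventually has no zero on $\mathcal D$. So it has constant absolute value on $\mathcal D$. The same then holds for its uniform limit $g^*(\cdot,0)$. But this limit vanishes at $c_0$ without vanishing identically, which is a contradiction.

Thus $f$ divides $\eta$ in $\La[1/p]$. The converse is Corollary \ref{easy}.
\end{proof}

Theorem \ref{B} follows from Theorems \ref{main1} and \ref{main2}.

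\begin{rem}\label{ex}\rm
Let $n_1,n_2\ge2$. Let $A_1,A_2$ be elliptic curves over $\Q$, each with a prime of multiplicative reduction at which the other has good reduction. Suppose that all their bad primes are inert in $F$. Let $\xi_l$ be a conjugate self-dual Hecke character, unramified at the split primes, of infinity type $(z/|z|)^{m_l}$. We take $m_l\equiv n-n_l\pmod2$ and $|m_1-m_2|>2n$. Let $\Pi_l$ be the twist by $\xi_l$ of the base change of $\mathrm{Sym}^{n_l-1}A_l$, which is automorphic by \cite{NT21}.

Condition (ii) is clear. Condition (i) holds because the two Steinberg components allow us to adjust the two signs in the multiplicity formula independently. Let $p$ be a large split prime with $a_p(A_l)\notin\{0,\pm1\}$. Then (iii) holds. By Serre's open image theorem, the commutator subgroup of $G_F$ acts on the two Tate modules through $\mathrm{SL}_2(\Z_p)^2$, which gives (iv).

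For (v), consider the ideles $(u,u^{-1})$ at $(\p,\bar\p)$ with $u\in\mu_{p-1}$. They act trivially on $F_\infty(\mu_{p^\infty})$, and the twisting character of $V$ takes the value $u^{\pm(m_1-m_2)}$ on them. Choose $(m_1-m_2)$-th powers $\alpha,\beta\in\mu_{p-1}$ with no multiplicative relation of small height. We can then take $\tau$ with eigenvalues $\alpha^{\pm1}$ and $\beta^{\pm1}$ on the Tate modules, and with twisting character $\alpha^{1-n_1}\beta^{1-n_2}$. The eigenvalue $1$ on $V$ is residually simple, and it moves when $\alpha$ varies in $\Z_p^\times$. So Theorem \ref{B} applies for a set of split primes of relative density one.
\end{rem}

\begin{thebibliography}{KMSW14}

\bibitem[AGRS10]{AGRS10} A.~Aizenbud, D.~Gourevitch, S.~Rallis, G.~Schiffmann, {\it Multiplicity one theorems}, Ann. of Math. 172 (2010).

\bibitem[AK13]{AK13} M.~Agarwal, K.~Klosin, {\it Yoshida lifts and the Bloch--Kato conjecture for the convolution $L$-function}, J. Number Theory 133 (2013).

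\bibitem[ANT20]{ANT20} P.~Allen, J.~Newton, J.~Thorne, {\it Automorphy lifting for residually reducible $l$-adic Galois representations, II}, Compositio Math. 156 (2020).

\bibitem[BC11]{BC11} J.~Bella\"iche, G.~Chenevier, {\it The sign of Galois representations attached to automorphic forms for unitary groups}, Compositio Math. 147 (2011).

\bibitem[BCZ22]{BCZ22} R.~Beuzart-Plessis, P.-H.~Chaudouard, M.~Zydor, {\it The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022).

\bibitem[BDSP12]{BDSP12} S.~B\"ocherer, N.~Dummigan, R.~Schulze-Pillot, {\it Yoshida lifts and Selmer groups}, J. Math. Soc. Japan 64 (2012).

\bibitem[BS91]{BS91} M.~Burger, P.~Sarnak, {\it Ramanujan duals II}, Invent. Math. 106 (1991).

\bibitem[Ca12]{Ca12} A.~Caraiani, {\it Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

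\bibitem[Ca14]{Ca14} A.~Caraiani, {\it Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem[CHT08]{CHT08} L.~Clozel, M.~Harris, R.~Taylor, {\it Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Em10]{Em10} M.~Emerton, {\it Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque 331 (2010).

\bibitem[FLO12]{FLO12} B.~Feigon, E.~Lapid, O.~Offen, {\it On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).

\bibitem[Ge19]{Ge19} D.~Geraghty, {\it Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).

\bibitem[GL21]{GL21} H.~Grobner, J.~Lin, {\it Special values of $L$-functions and the refined Gan--Gross--Prasad conjecture}, Amer. J. Math. 143 (2021).

\bibitem[Gr94]{Gr94} R.~Greenberg, {\it Iwasawa theory and $p$-adic deformations of motives}, Proc. Sympos. Pure Math. 55, Part 2 (1994).

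\bibitem[Ha21]{Ha21} M.~Harris, {\it Square root $p$-adic $L$-functions, I: Construction of a one-variable measure}, arXiv:1911.01925.

\bibitem[Hi81]{Hi81} H.~Hida, {\it Congruences of cusp forms and special values of their zeta functions}, Invent. Math. 63 (1981).

\bibitem[Hi06]{Hi06} H.~Hida, {\it Anticyclotomic main conjectures}, Doc. Math., Extra Volume Coates (2006).

\bibitem[HP25]{HP25} M.-L.~Hsieh, B.~Palvannan, {\it On the congruence ideal associated to $p$-adic families of Yoshida lifts}, arXiv:2505.09975.

\bibitem[HT93]{HT93} H.~Hida, J.~Tilouine, {\it Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules}, Ann. Sci. \'ENS 26 (1993).

\bibitem[HT94]{HT94} H.~Hida, J.~Tilouine, {\it On the anticyclotomic main conjecture for CM fields}, Invent. Math. 117 (1994).

\bibitem[JPSS81]{JPSS81} H.~Jacquet, I.~Piatetski-Shapiro, J.~Shalika, {\it Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981); correction by H.~Jacquet, Pacific J. Math. 260 (2012).

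\bibitem[KMSW14]{KMSW14} T.~Kaletha, A.~M\'inguez, S.~W.~Shin, P.-J.~White, {\it Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.

\bibitem[Le25]{Le25} Y.-S.~Lee, {\it Anticyclotomic Euler systems for CM fields}, arXiv:2508.05861.

\bibitem[Li23]{Li23} Y.~Liu, {\it Anticyclotomic $p$-adic $L$-functions for Rankin--Selberg product}, arXiv:2306.07039.

\bibitem[LLSS21]{LLSS} J.-S.~Li, D.~Liu, F.~Su, B.~Sun, {\it Rankin--Selberg convolutions for $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ for principal series representations}, arXiv:2109.05272.

\bibitem[LO18]{LO} F.~Lemma, T.~Ochiai, {\it Endoscopic congruences modulo adjoint $L$-values for $\mathrm{GSp}(4)$}, arXiv preprint (2018).

\bibitem[LTX24]{LTX24} Y.~Liu, Y.~Tian, L.~Xiao, {\it Iwasawa's main conjecture for Rankin--Selberg motives in the anticyclotomic case}, arXiv preprint (2024).

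\bibitem[Mo15]{Mo15} C.~P.~Mok, {\it Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[MR04]{MR04} B.~Mazur, K.~Rubin, {\it Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).

\bibitem[MVW87]{MVW87} C.~M{\oe}glin, M.-F.~Vign\'eras, J.-L.~Waldspurger, {\it Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291 (1987).

\bibitem[Ne06]{Ne06} J.~Nekov\'a\v r, {\it Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[NT21]{NT21} J.~Newton, J.~Thorne, {\it Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).

\bibitem[Ol06]{Ol06} R.~Ollivier, {\it Crit\`ere d'irr\'eductibilit\'e pour les s\'eries principales de $\GL_n(F)$ en caract\'eristique $p$}, J. Algebra 304 (2006).

\bibitem[PS08]{PS08} D.~Prasad, R.~Schulze-Pillot, {\it Generalised form of a conjecture of Jacquet and a local consequence}, J. reine angew. Math. 616 (2008).

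\bibitem[Sc18]{Sc18} P.~Scholze, {\it On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).

\bibitem[Sha84]{Sh84} F.~Shahidi, {\it Fourier transforms of intertwining operators and Plancherel measures for $\GL(n)$}, Amer. J. Math. 106 (1984).

\bibitem[Shi14]{Sh14} S.~W.~Shin, {\it On the cohomological base change for unitary similitude groups}, appendix to a paper of W.~Goldring, Compositio Math. 150 (2014).

\bibitem[Th22]{Th22} J.~Thorne, {\it On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.

\bibitem[Wi95]{Wi95} A.~Wiles, {\it Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. 141 (1995).

\end{thebibliography}
\end{document}
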